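# Sharp Smith inequalities for the Heegaard Floer homology of covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lidman and Manolescu proved that, with mod $p$ coefficients, $\dim\widehat{HF}(Y,\mathfrak s)\le\dim\widehat{HF}(\tilde Y,\pi^*\mathfrak s)$ for a regular $p^n$-fold cover by a rational homology sphere. We extend this to all closed oriented 3-manifolds and all primes. The inequality survives unchanged unless some step of the cover is induced from an infinite cyclic cover. Each such step costs a factor $p$. We show that this loss really occurs, which answers a question of Lidman and Manolescu in the negative. We also prove Smith inequalities for sutured manifolds and for cyclic branched covers of prime power degree.

## 1. Introduction

Throughout, $p$ is a prime, and coefficients are in $\mathbb F=\mathbb Z/p$ unless stated otherwise. For a closed connected oriented 3-manifold $Y$, put
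$$h(Y,\mathfrak s)=\dim\widehat{HF}(Y,\mathfrak s;\mathbb F),\qquad h(Y)=\sum_{\mathfrak s}h(Y,\mathfrak s).$$
Signs are fixed by the canonical orientations of Abouzaid and Manolescu [AM], which come from the Lie group spin structures on the Heegaard tori. This choice is immaterial for $p=2$ and for rational homology spheres.

### Previous results

- Lidman and Manolescu [LM, Theorem 1.1 and Corollary 1.3] proved that $h(Y,\mathfrak s)\le h(\tilde Y,\pi^*\mathfrak s)$ for a regular $p^n$-fold cover with $b_1(\tilde Y)=0$. They asked whether $\operatorname{rk}\widehat{HF}(Y,\mathfrak s)\le\operatorname{rk}\widehat{HF}(\tilde Y,\pi^*\mathfrak s)$ for every cover of closed oriented 3-manifolds [LM, Question 1.9].
- Large [La] proved $h(Y)\le 2h(\tilde Y)$ for double covers induced from infinite cyclic covers, extending work of Lipshitz and Treumann [LT].
- For double branched covers, rank inequalities were proved for knot Floer homology by Hendricks [Hen] and Large [La], and for $\widehat{HF}$ by Hendricks, Lidman and Lipshitz [HLL]. Karakurt and Lidman [KL] treated maps between Seifert homology spheres.
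- For odd $p$, Bao, Lawson and Mak [BLM] recently extended the Seidel–Smith localization theorem [SS]. They assume a stable normal trivialization, which is not generally available for symmetric products, and they leave Heegaard Floer applications to separate work.

### New results

Call a regular $p$-fold cover *integral* if its class in $H^1(Y;\mathbb Z/p)$ lifts to $H^1(Y;\mathbb Z)$.

**Theorem A.** *Let $\pi:\tilde Y\to Y$ be a regular cover of closed connected oriented 3-manifolds.*

*(a) If $\pi$ has degree $p$ and is not integral, then $h(Y,\mathfrak s)\le h(\tilde Y,\pi^*\mathfrak s)$ for all $\mathfrak s$.*

*(b) If $\pi$ has degree $p$, and either $\pi$ is integral or $p$ is odd, then $\sum_{\pi^*\mathfrak s=\mathfrak t}h(Y,\mathfrak s)\le p\,h(\tilde Y,\mathfrak t)$ for all $\mathfrak t$.*

*(c) If $\pi$ has degree $p^n$, factor it as a tower of $n$ regular $p$-fold covers, and let $m$ of them be integral. Then, for all $\mathfrak s$,*
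$$h(Y,\mathfrak s)\le p^m\,h(\tilde Y,\pi^*\mathfrak s).$$

Part (c) follows at once from (a) and (b). If $b_1(\tilde Y)=0$ then $m=0$, and we recover the Lidman–Manolescu inequality without gauge theory. We also have $m=0$ for every cyclic $p^n$-fold cover of a rational homology sphere, whatever $b_1(\tilde Y)$ is. Indeed, at each stage the preimage of a loop generating the deck group is a torsion class on which the next covering class is nonzero.

The constant $p^m$ is optimal for every $p$ and $m$.

**Theorem B.** *For every integer $q\ge2$ there are a cyclic $q$-fold cover $\tilde Y\to Y$ and a spin$^c$ structure $\mathfrak s$ such that, over every field and for every orientation system,*
$$\dim\widehat{HF}(Y,\mathfrak s)\ge2q\qquad\text{and}\qquad\dim\widehat{HF}(\tilde Y,\pi^*\mathfrak s)\le2.$$
*In particular, the answer to [LM, Question 1.9] is no. For $q=2$ one can take $\tilde Y=S^3_0(T_{3,5})$.*

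**Theorem C.** *(a) Let $\tilde M\to M$ be a regular $p^n$-fold cover of connected balanced sutured manifolds. If $p=2$, assume it is the cyclic cover defined by the reduction of a class in $H^1(M;\mathbb Z)$. Then, for all $\mathfrak t$,*
$$\sum_{\pi^*\mathfrak s=\mathfrak t}\dim SFH(M,\mathfrak s)\le\dim SFH(\tilde M,\mathfrak t).$$

*(b) Let $J\subset Y$ be a nonempty oriented null-homologous link, and let $(\tilde Y,\tilde J)$ be the $p^n$-fold cyclic branched cover determined by a Seifert surface. Then*
$$h(Y)\le h(\tilde Y)\qquad\text{and}\qquad\dim\widehat{HFL}(Y,J)\le\dim\widehat{HFL}(\tilde Y,\tilde J).$$
*If $\tilde Y$ is a $\mathbb Z/p$-L-space, then so is $Y$.*

To my knowledge, the following are new:

- Theorem A(a) whenever $b_1(\tilde Y)>0$, including for $p=2$;
- Theorem A(b) for odd $p$ and $b_1(\tilde Y)>0$;
- Theorem B;
- Theorem C for odd $p$.

For $p=2$, Theorems A(b) and C essentially recover the results of [La] and [HLL]. We do not treat $HF_{\rm red}$ or irregular covers.

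### Method

We add branch points outside the Heegaard surface and drag the diagram across them until the cover over it is trivial. The lifted Floer complex is then a $p$-th tensor power. The old and new Heegaard tori upstairs need not be isotopic, but their fixed sets are. A Poincaré duality argument (Proposition 3.1) shows that this suffices to compare their equivariant Floer groups. No equivariant transversality theorem is needed.

Comparing with the permutation action on a power is an idea used in [Se2], [SZ], [LT] and [La]. Our Borel construction is that of Cazassus [Ca].

## 2. Standard facts about Floer cohomology

Lagrangians are closed and exact, and lie in Liouville manifolds. For a Stein manifold we use the completion of a large sublevel set. Each Lagrangian carries a primitive of the Liouville form and, if $p$ is odd, an orientation and a spin structure. Floer complexes split over the components of the path space.

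**(F1) Composition and duality** [Se1, §§8, 12]. The groups $HF(L,K)$ are the morphism spaces of a category, with $HF(L,L)=H^*(L)$. An even-degree cohomology class of the ambient manifold acts in the same way through $H^*(L)$ and through $H^*(K)$. The pairing
$$HF(K,L)\otimes HF(L,K)\longrightarrow H^*(L)\xrightarrow{\ \int\ }\mathbb F$$
is perfect.

**(F2) Action** (see [KS]). The action gives a decreasing filtration of the Floer complex. Write $HF^{\ge a}$ for the cohomology of the subcomplex at level $a$, write $\mathcal F^a$ for its image in $HF$, and put $\operatorname{gr}^a=\mathcal F^a/\mathcal F^{>a}$. Composition adds levels, and $H^*(L)$ has level $0$. If $L'$ is obtained from $L$ by a Hamiltonian with $|H_t|\le\epsilon$, there are mutually inverse morphisms between them in $\mathcal F^{-\epsilon}$.

**(F3) Clean intersections** [Po], [Sc], [FOOO]. Suppose that $L$ and $L'$ meet cleanly. The graded piece of the Floer complex at level $a$ has cohomology $\bigoplus_C H^*(C;\mathfrak o_C)$. Here $C$ runs over the components of $L\cap L'$ of action $a$, and $\mathfrak o_C$ is a local system with holonomy $\pm1$. The ring $H^*(L)$ acts by restriction and cup product. The system $\mathfrak o_C$ is trivial if $C$ is orientable and the quarter turn from the normal bundle of $C$ in $L$ to its normal bundle in $L'$ identifies the spin structures along $C$.

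**(F4) Products and covers** (see [Ab] for local coefficients). Product Floer data give the tensor product complex. The complex of the zero section of a cotangent bundle with itself is a Morse complex.

For a regular cover of the ambient manifold with group $G=\langle\sigma\rangle\cong\mathbb Z/p$, the complex $D$ of the preimages of two Lagrangians is free over $\mathbb F[G]$, and $D^G$ is the complex downstairs. The standard generator $u\in H^2(BG)$ acts on $H(D^G)$, up to sign, as the double connecting map of
$$0\to D^G\to D\xrightarrow{\sigma-1}D\xrightarrow{(\sigma-1)^{p-1}}D^G\to0.$$

Finally, sutured Floer homology [Ju] is the Floer cohomology of the two Heegaard tori, taken in the appropriate order and with their Lie group spin structures [Pe], [AM].

## 3. Lagrangians with the same fixed set

Let $G=\langle\sigma\rangle\cong\mathbb Z/p$ act on a Liouville manifold $Z$, preserving the Liouville form. Let $X$ be a component of the fixed set, with symplectic normal bundle $\nu$.

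For $N\ge1$ let $S=S^{2N+1}$, with its standard free $G$-action, and let $Q=S/G$. For a connected invariant Lagrangian $L$, set
$$L_N=(L\times S)/G\ \subset\ Z_N=(Z\times T^*S)/G.$$
This is an exact Lagrangian in a Liouville manifold. For odd $p$ we assume that the spin structure of $L$ is invariant. The action then lifts uniquely to it, so $L_N$ is spin.

The class $u\in H^2(Q)$ pulls back to $Z_N$ and satisfies $u^{N+1}=0$. The word *bounded* and the symbol $O(1)$ mean bounded independently of $N$. Since $u$ is nilpotent:

> $(*)$ A module of bounded dimension is killed by a bounded power of $u$.

Say that invariant Lagrangians $L$ and $L'$ *match* if the following hold.

1. Their fixed sets are the same connected orientable submanifold $C\subset X$, and their primitives agree on $C$.
2. The normal bundles $\nu_L,\nu_{L'}\subset\nu|_C$ of $C$ in $L$ and $L'$ are homotopic through invariant Lagrangian subbundles.
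3. If $p$ is odd, this homotopy carries the spin structure of $TL|_C$ to that of $TL'|_C$.

**Proposition 3.1.** *Suppose $L$ and $L'$ match, and let $\epsilon>0$. There is a $k$ such that, for every $N$, there exist*
$$m\in\mathcal F^{-\epsilon}HF(L_N,L'_N),\qquad m'\in\mathcal F^{-\epsilon}HF(L'_N,L_N)$$
*with $m'\circ m=u^k\in H^*(L_N)$.*

*Proof.* **Making the intersection clean.** Choose an invariant compatible complex structure $J$ on $\nu$. Follow the given homotopy from $\nu_{L'}$ to $\nu_L$ by the quarter turn to $J\nu_L$. This path is generated by invariant, fibrewise quadratic Hamiltonians on $\nu|_C$.

Extend these to a tubular neighbourhood of $X$ and cut them off at distance $r$ from $X$. The resulting invariant Hamiltonians have size $O(r^2)$. Their flow fixes $X$ pointwise and makes $L'$ meet $L$ cleanly along $C$. The rest of the intersection is compact and lies where $G$ acts freely, so a small invariant perturbation makes it transverse.

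By (F2), it suffices to find $m,m'\in\mathcal F^0$ for the new pair. Now $L_N\cap L'_N$ consists of $C\times Q$, which has action $0$, and a fixed number of copies of $S$. The local system on $C\times Q$ is trivial by (F3). To see this for odd $p$, note that the two spin structures agree on the odd-degree cover $C\times S$, hence on $C\times Q$. Each copy of $S$ contributes only two dimensions in (F3).

**Finding $m$.** Put $A=H^*(L_N)$. The exact sequences of the action filtration give $A$-linear maps
$$HF(L_N,L'_N)\xleftarrow{\ \iota\ }HF^{\ge0}(L_N,L'_N)\xrightarrow{\ \rho\ }H^*(C\times Q),$$
both with kernel and cokernel of bounded dimension. By $(*)$, there are a bounded $j$ and a class $m_0$ with $\rho(m_0)=u^j$. Put $m=\iota(m_0)$.

We claim that the annihilator of $m$ in $A$ has bounded dimension. The space $L_N\setminus(C\times Q)$ is a sphere bundle over $(L\setminus C)/G$. By the Gysin sequence, its compactly supported cohomology has bounded dimension. So restriction $A\to H^*(C\times Q)$ has bounded kernel.

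Multiplication by $u^j$ on $H^*(C)\otimes H^*(Q)$ also has bounded kernel. Hence so does $a\mapsto\rho(m_0a)=u^j\,a|_{C\times Q}$, and therefore so does $a\mapsto m_0a$. Since $\ker\iota$ is bounded, the claim follows.

**Finding $m'$.** Consider the $u$-invariant subspace
$$\mathfrak a=\{m'\circ m: m'\in HF(L'_N,L_N)\}\subset A.$$
An element $a\in A$ is orthogonal to $\mathfrak a$ for the Poincaré pairing exactly when $\int m'\circ m\circ a=0$ for all $m'$. By (F1), this means $m\circ a=0$. So $A/\mathfrak a$ has bounded dimension, and by $(*)$ a bounded power of $u$ has the form $m'\circ m$.

Finally, $HF(L'_N,L_N)/\mathcal F^0$ has bounded dimension. Multiplying $m'$ by a further bounded power of $u$ puts it in $\mathcal F^0$. ∎

For a finite-dimensional $\mathbb F[G]$-module $V$, let $\tau(V)$ be the number of Jordan blocks of $\sigma$ of size less than $p$. This is the dimension of each Tate cohomology group $\hat H^i(G;V)$. So $\tau$ is subadditive in short exact sequences, and $\tau(V)\le\dim V$.

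Let $L,K$ be invariant Lagrangians, and let $\mathfrak t$ be an invariant component of the space of paths between them. It determines a $G$-module $HF(L,K;\mathfrak t)$ and a filtered summand $HF(L_N,K_N;\mathfrak t)$.

**Lemma 3.2.** $\ \dim HF(L_N,K_N;\mathfrak t)\le2N\,\tau\big(HF(L,K;\mathfrak t)\big)+O(1)$.

*Proof.* Put $V=HF(L,K;\mathfrak t)$ and $D=CF(L\times S,K\times S;\mathfrak t)$. By (F4) and naturality of the Künneth isomorphism, $H(D)\cong V\otimes H^*(S)\cong V\oplus V$ as $G$-modules.

The module $\mathbb F[G]$ is both projective and injective. So a maximal free summand of $H(D)$ splits off the complex, and $D\cong\mathbb F[G]^a\oplus D'$. Here $a\le2\dim V$, and $H(D')$ has exactly $2\tau(V)$ Jordan blocks.

The cone of $\sigma-1$ on $D'$ therefore has cohomology of dimension $4\tau(V)$. By the sequence in (F4), this dimension also equals $2\dim\ker u$, where $u$ acts on $H(D'^G)$. Thus $\dim\ker u=2\tau(V)$. Since $u^{N+1}=0$, we get $\dim H(D^G)\le a+2(N+1)\tau(V)$. ∎

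## 4. Covers of Heegaard diagrams

Let $\mathcal H=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ be an admissible balanced sutured diagram, with $\Sigma$ connected and $d\ge1$ curves in each family. Let $B_0\subset\operatorname{int}\Sigma$ be a finite set disjoint from the curves. Let $\phi\in H^1(\Sigma\setminus B_0;\mathbb Z/p)$ vanish on every curve. Write $\mu_b$ for a small positive loop around a point $b$. Assume one of the following.

- **(I)** $\phi$ is the reduction of an integral class $\Phi$ that vanishes on every curve and has $\Phi(\mu_b)=1$ for all $b\in B_0$.
- **(II)** $p$ is odd and $B_0=\emptyset$.

Let $\tilde{\mathcal H}$ be the preimage of $\mathcal H$ in the branched cover $\tilde\Sigma\to\Sigma$ defined by $\phi$. A generator $\mathbf x$ lifts to the generator $\pi^*\mathbf x=\pi^{-1}(\mathbf x)$. Domains lift too, so we obtain a map $\pi^*$ on spin$^c$ classes of generators. If $B_0=\emptyset$, this is the usual pullback, as one sees by pulling back a Morse function.

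**Theorem 4.1.** *For every $\mathfrak t$ in the image of $\pi^*$,*
$$\sum_{\pi^*\mathfrak s=\mathfrak t}\dim SFH(\mathcal H,\mathfrak s)\le\tau\big(SFH(\tilde{\mathcal H},\mathfrak t)\big).$$

The proof occupies the rest of this section.

### Step 1. Trivializing the cover by an isotopy

Let $\Sigma^+$ be $\Sigma$ with an open collar attached. By admissibility, there is an area form on $\Sigma^+$ giving every periodic domain area zero [OS1, Lemma 4.12]. It therefore has a primitive $\theta$ for which all the curves are exact. After a small Hamiltonian perturbation of $\boldsymbol\alpha$, the generators $\mathbf x$ have distinct actions $\mathcal A(\mathbf x)$.

Enlarge $B_0$ to a nonempty finite set $B$ by adding points of $\Sigma^+\setminus\Sigma$. Choose a motion of the points of $B$, without collisions, that ends in $\Sigma^+\setminus\Sigma$. Realize it as $\psi_t^{-1}(B)$, where $\psi_t$ is a compactly supported Hamiltonian isotopy of $\Sigma^+$. Then $\Sigma'=\psi_1(\Sigma)$ is disjoint from $B$.

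For a loop $c\subset\Sigma\setminus B_0$, let $n_b(c)$ be the signed number of times that $\psi_t(c)$ crosses $b$. Thus
$$[\psi_1c]=[c]+\sum_{b\in B}n_b(c)\,\mu_b\quad\text{in }H_1(\Sigma^+\setminus B).$$
The class $n_b$ is dual to the path traced by $b$. Arcs generate $H_1(\Sigma,\partial\Sigma;\mathbb Z)\cong H^1(\Sigma;\mathbb Z)$. So the sum of the $n_b$ over a set of added points can be made any prescribed class in $H^1(\Sigma;\mathbb Z)$.

We now choose the motion and a partition $B=B_+\sqcup B_-$. Write $n_\pm=\sum_{b\in B_\pm}n_b$.

- In case (I), take $B_-=\emptyset$. For $b,b'\in B_0$ we have $n_b(\mu_{b'})=-\delta_{bb'}$, so $\Phi+\sum_{b\in B_0}n_b$ extends over $\Sigma$. We can therefore choose the added points so that $n_+=-\Phi$.
- In case (II), choose $\Phi\in H^1(\Sigma;\mathbb Z)$ with $4\Phi\equiv\phi\pmod p$, and arrange that $n_\pm=\mp2\Phi$.

Extend $\phi$ over $\Sigma^+\setminus B$ by setting $\phi(\mu_b)=\pm1$ for $b\in B_\pm$. Let $\pi:\tilde\Sigma^+\to\Sigma^+$ be the resulting branched cover. In both cases,
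$$\phi(\psi_1c)=\phi(c)+n_+(c)-n_-(c)=0\pmod p,$$
so **the cover is trivial over $\Sigma'$**. Moreover, for every curve $c$ of the diagram,
$$n_+(c)=-n_-(c)\ \text{ is even, and is zero if }p=2.\tag{1}$$

Put $\boldsymbol\alpha'=\psi_1\boldsymbol\alpha$ and $\boldsymbol\beta'=\psi_1\boldsymbol\beta$.

### Step 2. The symplectic manifold

Choose a complex structure on $\Sigma^+$ compatible with its orientation. The group $G$ acts on the Stein manifold $Z=\operatorname{Sym}^{pd}(\tilde\Sigma^+)$. Pullback of divisors identifies $X=\operatorname{Sym}^d(\Sigma^+)$ with a component of the fixed set.

Let $L,K,L',K'\subset Z$ be the tori defined by the preimages of $\boldsymbol\alpha,\boldsymbol\beta,\boldsymbol\alpha',\boldsymbol\beta'$, with their Lie group spin structures. Their fixed sets are $\mathbb T_\alpha,\mathbb T_\beta,\mathbb T_{\alpha'},\mathbb T_{\beta'}\subset X$.

Since $\Sigma^+$ is an open Riemann surface, $\theta^{0,1}$ is $\bar\partial$-exact. So after adding an exact form we have $\theta=d^c\varphi$, with $\varphi$ strictly subharmonic. Perturb $\pi^*\varphi$ near the ramification points, away from the four families of curves, to an invariant strictly subharmonic function $\tilde\varphi$.

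The functions $\sum\tilde\varphi(y_i)$ on $Z$ and $p\sum\varphi(z_i)$ on $X$ are continuous and strictly plurisubharmonic, and they are smooth off the diagonals. As in [Pe], we smooth them, using Richberg's theorem [CE, §3.2]. This gives smooth strictly plurisubharmonic functions $P$ on $Z$ and $P_X$ on $X$. We leave the first unchanged near $L\cup K\cup L'\cup K'$, and the second unchanged near $\bigcup_t\psi_t(\mathbb T_\alpha\cup\mathbb T_\beta)$. Average $P$ over $G$.

Let $R$ be an invariant exhausting strictly plurisubharmonic function on $Z$ that is negative on these compact sets. For large $\kappa$, replace each of $P$ and $P_X$ by its regularized maximum with $\kappa(R-1)$ on $\{R\le2\}$, and by $\kappa(R-1)$ elsewhere.

Give $Z$ the Liouville form $d^cP$. The four tori are then invariant exact Lagrangians. In particular, $\tilde{\mathcal H}$ is admissible. Also, $P|_X=P_X$ near the four fixed tori and outside a compact set.

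### Step 3. The two Floer complexes

No component of the complement of $\tilde\Sigma$, or of $\pi^{-1}(\Sigma')$, is relatively compact in $\tilde\Sigma^+$. By positivity of intersections, the holomorphic strips for $(L,K)$ lie in a compact subset of $\operatorname{Sym}^{pd}(\operatorname{int}\tilde\Sigma)$. Likewise, those for $(L',K')$ lie in a compact subset of $\operatorname{Sym}^d(\operatorname{int}\Sigma')^p$. By Gromov compactness, strips stay near these compact sets after small perturbations of the complex structure. This has two consequences.

First, $HF(L,K;\mathfrak t)=SFH(\tilde{\mathcal H},\mathfrak t)$. We normalize primitives so that $\pi^*\mathbf x$ has action $p\mathcal A(\mathbf x)$.

Second, near the strips for $(L',K')$ we may use the product of $p$ copies of a small regular perturbation for $(\Sigma',\boldsymbol\alpha',\boldsymbol\beta')$. This choice is regular and invariant. Hence
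$$CF(L',K')\cong\mathcal C^{\otimes p},\tag{2}$$
where $\mathcal C$ is a Floer complex for $\mathcal H$, filtered by $\mathcal A$. The group $G$ permutes the factors, with Koszul signs. The isomorphism respects actions up to an overall constant.

### Step 4. The tori match

Apply Moser's argument to the linear path from $d^cP_X$ to $d^cP|_X$. It gives a compactly supported isotopy $\rho_s$ of $X$, fixed near the four fixed tori, such that $\rho_1$ identifies the two symplectic forms.

On $\mathbb T_\alpha\cup\mathbb T_\beta$, the isotopy $\operatorname{Sym}^d\psi_t$ agrees with a compactly supported Hamiltonian isotopy for $dd^cP_X$. Conjugate that isotopy by $\rho_1$, and extend its Hamiltonian invariantly to $Z$. We obtain an equivariant Hamiltonian isotopy $\Psi_t$ of $Z$. On $\mathbb T_\alpha\cup\mathbb T_\beta$, the paths of maps $\Psi_t$ and $\operatorname{Sym}^d\psi_t$ have the same endpoints. They are homotopic relative to endpoints, by means of $\rho_s$.

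**Claim.** *After adding constants to primitives, $\Psi_1^{-1}L'$ matches $L$, and $\Psi_1^{-1}K'$ matches $K$.*

*Proof.* The fixed sets agree. It remains to join the normal Lagrangian subbundles over the path $\operatorname{Sym}^d\psi_t$, compatibly with spin structures. By polar decomposition, it suffices to do this through invariant totally real subbundles.

Let $\mathcal E$ be the normal bundle of $\Sigma^+$ in $\operatorname{Sym}^p(\tilde\Sigma^+)$. At a divisor $z_1+\dots+z_d\in X$ with distinct points, we have $\nu=\bigoplus\mathcal E_{z_i}$. So we may treat one curve $c$ at a time.

Put $\zeta=e^{2\pi i/p}$. Over a point of $B_\pm$, choose a coordinate $w$ with $z=w^p$ and $\sigma^*w=\zeta^{\pm1}w$. For $1\le k\le p-1$, choose a smooth $(1,0)$-form $\eta_k$ on $\tilde\Sigma^+$ with the following properties:

- $\sigma^*\eta_k=\zeta^k\eta_k$;
- $\eta_k$ has no zeros away from $\pi^{-1}(B)$;
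- near $\pi^{-1}(B)$ it equals $w^{a-1}dw$, where $a=k$ over $B_+$ and $a=p-k$ over $B_-$.

Such forms exist because complex line bundles on the open surface $\Sigma^+$ are trivial.

The functionals $(v_j)\mapsto\sum_j\eta_k(v_j)$ trivialize $\mathcal E$. Away from $B$ this is Fourier inversion. Near $B$ they are, up to constants, the differentials of the power sums $\sum_jw_j^a$ for $1\le a\le p-1$, and these are normal coordinates.

Let $\tilde c$ be a lift of $c$, and put $f_k=\eta_k(\dot{\tilde c}):S^1\to\mathbb C^*$. The normal space to the diagonal circle in the torus $\prod_j\sigma^j\tilde c$ consists of the vectors $(s_j\,\sigma^j_*\dot{\tilde c})_j$ with $s_j\in\mathbb R$ and $\sum s_j=0$. In our trivialization, its Lie group framing is
$$s\longmapsto(f_k\hat s_k)_{k=1}^{p-1},\qquad\hat s_k=\sum_j\zeta^{jk}s_j.$$

Define $f'_k$ in the same way for $\psi_1c$, and put $d_k=\deg f'_k-\deg f_k$. The tensor power $\eta_k^{\,p}$ descends to $\Sigma^+\setminus B$. Near a branch point it is a constant multiple of $z^{a-p}(dz)^p$. Counting crossings of branch points and using (1), we get
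$$p\,d_k=(k-p)\,n_+(c)-k\,n_-(c)=(2k-p)\,n_+(c).$$

If $p=2$, then $d_1=0$ and the two framings are homotopic.

If $p$ is odd, then $d_{p-k}=-d_k$ and every $d_k$ is even. So the second framing is homotopic to the first precomposed with the loop of real rotations $\hat s_k\mapsto e^{id_k\vartheta}\hat s_k$. This loop does not change the subbundle. Its class in $\pi_1(SO)$ is $\sum_{k<p/2}d_k\equiv0\pmod2$, so it does not change the spin structure either. ∎

Replace $L',K'$ by their images under $\Psi_1^{-1}$. Then (2) still holds. The constant in (2) is now zero, because the primitives agree with those of $L$ and $K$ on the fixed sets.

### Step 5. Counting

Call a generator $\mathbf x$ *essential* if $\operatorname{gr}^{\mathcal A(\mathbf x)}H(\mathcal C)\ne0$. Since the actions are distinct, the class $\mathfrak s$ contains exactly $\dim SFH(\mathcal H,\mathfrak s)$ essential generators.

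A finite filtered complex over a field is a filtered direct sum of one-dimensional complexes and acyclic two-dimensional ones. So each essential $\mathbf x$ gives a filtered summand $\mathbb Fe\subset\mathcal C$ at level $\mathcal A(\mathbf x)$. This gives a filtered $G$-summand $\mathbb Fe^{\otimes p}\subset\mathcal C^{\otimes p}$, on which $G$ acts trivially.

By (2) and (F4), we have $CF(L'_N,K'_N)=(\mathcal C^{\otimes p}\otimes C^*_{\rm Morse}(S))^G$. Therefore
$$\operatorname{gr}^{p\mathcal A(\mathbf x)}HF(L'_N,K'_N)\ \text{ has }H^*(Q)\text{ as an }\mathbb F[u]\text{-summand}.\tag{3}$$

Apply Proposition 3.1 to $(L',L)$ and to $(K',K)$. Composing with the resulting morphisms gives maps
$$HF(L'_N,K'_N)\longrightarrow HF(L_N,K_N)\longrightarrow HF(L'_N,K'_N).$$
By (F1), their composite is a bounded power of $u$. Each map lowers filtration levels by at most $2\epsilon$.

The filtrations jump only at actions of points of $L\cap K$ and $L'\cap K'$. These form a finite set independent of $N$. So for small $\epsilon$ both maps are filtered. Passing to graded pieces and using (3), we obtain
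$$\dim\operatorname{gr}^{p\mathcal A(\mathbf x)}HF(L_N,K_N)\ge2N-O(1)$$
for each essential $\mathbf x$.

The components of $L_N\cap K_N$ of action $p\mathcal A(\mathbf x)$ are $\{\pi^*\mathbf x\}\times Q$ and a bounded number of spheres. By (F3), all but boundedly many of these dimensions lie in the summand for the spin$^c$ class of $\pi^*\mathbf x$. Summing over essential generators gives
$$\dim HF(L_N,K_N;\mathfrak t)\ge2N\sum_{\pi^*\mathfrak s=\mathfrak t}\dim SFH(\mathcal H,\mathfrak s)-O(1).$$
Compare this with Lemma 3.2 and let $N\to\infty$. This proves Theorem 4.1. ∎

## 5. Proofs of Theorems C and A(b)

We first recall the effect of extra basepoints. After isotopies and handleslides, an $\ell$-pointed diagram for $Y$ is a one-pointed diagram together with $\ell-1$ pairs of small isotopic circles. These surround the other basepoints and lie in the region of the first. Its Floer homology in the class $\mathfrak s$ is therefore
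$$\widehat{HF}(Y,\mathfrak s)\otimes H^*(T^{\ell-1}).\tag{4}$$

**Proof of Theorem C.** (a) Factor the cover into regular $p$-fold covers. If $p=2$, each of them is integral by hypothesis. Apply Theorem 4.1 to each, with $B_0=\emptyset$.

(b) The inequality for $\widehat{HFL}$ is part (a) for the link exterior with meridional sutures.

For $\widehat{HF}$, let $\Phi\in H^1(Y\setminus J;\mathbb Z)$ be dual to the Seifert surface. On the $p$-fold cover, $\pi^*\Phi/p$ is again integral and takes the value $1$ on meridians. By induction, we may assume $n=1$.

Take a diagram for $J$ with one pair of basepoints $w_i,z_i$ on each of its $\ell$ components. Choose it admissible with respect to the $w_i$, and label the points so that $J$ crosses the surface positively at the $z_i$. Remove discs around the $w_i$ and put $B_0=\{z_i\}$. Then (I) holds, and $\tilde{\mathcal H}$ is an $\ell$-pointed diagram for $\tilde Y$.

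Apply Theorem 4.1 and cancel the factor $2^{\ell-1}$ coming from (4). This gives $h(Y)\le h(\tilde Y)$. It also bounds each $h(Y,\mathfrak s)$ by some $h(\tilde Y,\mathfrak t)$. Since $b_1(Y)\le b_1(\tilde Y)$, the statement about L-spaces follows. ∎

**Proof of Theorem A(b).** Let $\mathcal H$ be an admissible one-pointed diagram for $Y$. Then $\tilde{\mathcal H}$ is a $p$-pointed diagram for $\tilde Y$. We may assume $\mathfrak t$ is in the image of $\pi^*$. Put $V=SFH(\tilde{\mathcal H},\mathfrak t)$. By Theorem 4.1, it suffices to show that $\tau(V)\le p\,h(\tilde Y,\mathfrak t)$.

Let $E=H^1(\tilde\Sigma;\mathbb F)$, and let $E_0\subset E$ consist of the classes vanishing on $\partial\tilde\Sigma$. As a $G$-module, $E/E_0$ is the augmentation ideal $I\subset\mathbb F[G]$.

The algebra $\Lambda^*E$ acts on $V$ through $E\to H^1(L)$, compatibly with $G$. If we forget $G$, this is the usual homological action, which is invariant under isotopies and handleslides [Ni]. In the model (4), $E_0$ acts on the first factor only. A complement of $E_0$ acts by exterior multiplication on the second factor, which is $\Lambda^*I$.

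It follows that each $G$-module $V_j=E_0^jV/E_0^{j+1}V$ is free over $\Lambda^*I$. Moreover, the $G$-modules $H_j=V_j/(I\wedge V_j)$ satisfy $\sum_j\dim H_j=h(\tilde Y,\mathfrak t)$. Filter $V_j$ by the submodules $\Lambda^{\ge k}I\cdot V_j$. The quotients are the $G$-modules $\Lambda^kI\otimes H_j$, for $0\le k\le p-1$.

For $0<k<p$ there is an exact sequence
$$0\to\Lambda^kI\to\Lambda^k\mathbb F[G]\to\Lambda^{k-1}I\to0.$$
Its middle term is free, since $G$ acts freely on the $k$-element subsets of $G$. Tensor with $H_j$ and take Tate cohomology. By induction on $k$, we get $\tau(\Lambda^kI\otimes H_j)=\tau(H_j)\le\dim H_j$. Subadditivity now gives $\tau(V)\le p\sum_j\dim H_j=p\,h(\tilde Y,\mathfrak t)$. ∎

## 6. Proof of Theorem A(a)

To remove the factor $p$, we realize $\widehat{HF}(Y,\mathfrak s)$ inside the sutured Floer homology of a link exterior.

Let $J=J_1\cup\dots\cup J_\ell\subset Y$ be a framed link whose components have finite order in $H_1(Y;\mathbb Z)$. Let $M$ be its exterior. The meridians $\mu_i$ freely generate the kernel of $H_1(M;\mathbb Z)\to H_1(Y;\mathbb Z)$. Let $M_n$ be $M$ with two sutures of slope $\lambda_i+n\mu_i$ on the $i$-th boundary torus $T_i$.

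The sutured manifold $M_n$ is $Y$ cut open along a union $A$ of oriented annuli. A vector field representing a relative spin$^c$ structure on $M_n$ reglues to a field on the exterior of $\partial A$, which is meridional on the boundary. Extend it by the standard rotationally symmetric field that has the oriented link $\partial A$ as closed orbits. This defines a map
$$r:\operatorname{Spin}^c(M_n)\to\operatorname{Spin}^c(Y).$$
It is equivariant for $H_1(M;\mathbb Z)\to H_1(Y;\mathbb Z)$, it commutes with pullback under unbranched covers, and it does not use an orientation of $J$.

The next lemma is a version of the large surgery theorem [OS3, §4]; compare [Hed] for the dual knot. We include a proof because we need signs and spin$^c$ structures.

**Lemma 6.1.** *Let $n\to\infty$ through even integers. For all but $O(n^{\ell-1})$ structures $\xi$, the dimension of $SFH(M_n,\xi)$ is either $0$ or $2^{\ell-1}h(Y,r(\xi))$. If $h(Y,\mathfrak s)\neq0$, the second value is taken by at least $n^\ell-O(n^{\ell-1})$ elements of $r^{-1}(\mathfrak s)$.*

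*Proof.* **The diagrams.** Choose a Morse function on $M$ that is maximal on $\partial M$ and has $\ell$ minima and no interior maxima. Arrange that chosen points $w_i\in\lambda_i\setminus\mu_i$ flow down to distinct minima. This gives a diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta_0)$ for $M$. With $\boldsymbol\beta=\boldsymbol\beta_0\cup\{\mu_i\}$ and basepoints $w_i$, it gives an $\ell$-pointed diagram for $Y$, which we may take to be admissible.

Replace each $w_i$ by two punctures $w_i^\pm$, one on each side of $\lambda_i$. This does not change $CF(\boldsymbol\alpha,\boldsymbol\beta)$.

Let $\lambda_{i,n}$ be $\lambda_i$ wound $n$ times in a thin annulus around $\mu_i$. Let $\boldsymbol\delta$ consist of the $\lambda_{i,n}$ and small Hamiltonian translates of $\boldsymbol\beta_0$. The punctured diagram $(\boldsymbol\alpha,\boldsymbol\delta)$ presents the exterior of the cores of the surgery solid tori, with their meridians as sutures. This sutured manifold is $M_n$.

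**The generators.** Each point $x\in\mu_i\cap\boldsymbol\alpha$ gives $n$ consecutive points $x_1,\dots,x_n\in\lambda_{i,n}\cap\boldsymbol\alpha$. So each generator $\mathbf x$ of $(\boldsymbol\alpha,\boldsymbol\beta)$ gives generators $\mathbf x_{\mathbf j}$ of $(\boldsymbol\alpha,\boldsymbol\delta)$, for $\mathbf j\in\{1,\dots,n\}^\ell$. There are only $O(n^{\ell-1})$ other generators.

With suitable orientations of the meridians,
$$\mathfrak s(\mathbf x_{\mathbf j})-\mathfrak s(\mathbf y_{\mathbf j'})=e(\mathbf x,\mathbf y)+\sum_i(j_i-j_i')\mu_i.\tag{5}$$
Here $e(\mathbf x,\mathbf y)\in H_1(M;\mathbb Z)$ lifts $\mathfrak s(\mathbf x)-\mathfrak s(\mathbf y)$ and lies in a finite set independent of $n$. To see this, join the two generators by arcs of $\lambda_{i,n}$ that stay in the winding annuli.

Discard every class containing one of the other generators. Also discard every class containing some $\mathbf x_{\mathbf j}$ with $\mathbf j$ within a sufficiently large fixed distance of the boundary of the cube. This discards $O(n^{\ell-1})$ classes.

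Let $\xi=\mathfrak s(\mathbf x_{\mathbf j})$ be a remaining class. By (5) and the independence of the $\mu_i$, the rule $\mathbf y_{\mathbf j'}\mapsto\mathbf y$ is a bijection from the generators in $\xi$ to those in $\mathfrak s(\mathbf x)$. For each fixed $\mathbf x$, there are $n^\ell-O(n^{\ell-1})$ such classes $\xi$.

**The differential.** Choose a primitive of an area form for which $\boldsymbol\alpha$ and $\boldsymbol\beta$ are exact and their generators have distinct actions. The short arc from $w_i^-$ to $w_i^+$ meets only the curve $\lambda_{i,n}$. By adding closed forms supported near these arcs, we can make $\boldsymbol\delta$ exact too.

In the diagram $(\boldsymbol\delta,\boldsymbol\beta)$, the only unpunctured regions are the thin bigons. They cancel in pairs, because each curve and its translate have the same spin structure. So the top generator $\Theta$ is a cycle.

Multiplication by $\Theta$, followed by projection, gives a chain map
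$$CF(\boldsymbol\alpha,\boldsymbol\delta;\xi)\to CF(\boldsymbol\alpha,\boldsymbol\beta;\mathfrak s(\mathbf x)).$$
Make the winding annuli and the bigons very thin. There is then exactly one holomorphic triangle of small area from $\mathbf y_{\mathbf j'}$ to $\mathbf y$. It is the product of the evident triangles in the thin regions. In particular, these two generators have nearly equal actions. In the bases ordered by action, the chain map is therefore triangular with diagonal entries $\pm1$, so it is an isomorphism. By (4),
$$\dim SFH(M_n,\xi)=2^{\ell-1}h(Y,\mathfrak s(\mathbf x)).$$

**The spin$^c$ structure.** It remains to show that $r(\mathfrak s(\mathbf x_{\mathbf j}))=\mathfrak s(\mathbf x)$. Let $x$ be the coordinate of $\mathbf x$ on $\mu_i$. Enlarge the tubular neighbourhood of $J_i$ by a collar of $T_i$ and by neighbourhoods of the two downward flow lines from $w_i$ and $x$. The result is a solid torus $U_i$.

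The two spin$^c$ structures are represented by vector fields that agree outside the $U_i$. Their difference is therefore a sum of classes $c_i\in H_1(U_i;\mathbb Z)\cong\mathbb Z$. Each $c_i$ is determined by the local picture on $T_i$. This consists of $\mu_i$, $\lambda_{i,n}$, the unordered pair $w_i^\pm$, the short $\alpha$-arc through $x$, and the point $x_{j_i}$. By (5), $c_i$ does not depend on $j_i$, because $\mu_i$ bounds in $U_i$.

Since $n$ is even, this picture can be made invariant under the elliptic involution of $T_i$, apart from the change $j_i\mapsto n+1-j_i$. That involution extends to an orientation-preserving involution of $U_i$ that acts by $-1$ on $H_1(U_i;\mathbb Z)$. It respects both constructions, since neither uses an orientation of $J_i$. Hence $c_i=-c_i$, and so $c_i=0$. ∎

**Proof of Theorem A(a).** Let $\phi$ be the class of the cover. Since $\phi$ has no integral lift, it is nonzero on the torsion subgroup of $H_1(Y;\mathbb Z)$. The complement of a proper subgroup generates the whole group. So we can choose a link $J$ whose components generate the torsion subgroup and satisfy $\phi(J_i)\ne0$.

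The integral Bockstein of $\phi$ is a torsion class in $H^2(Y;\mathbb Z)$. It is therefore a combination of the Poincaré duals of the $J_i$, and it vanishes on $M$. Thus $\phi|_M$ has an integral lift. Theorem C(a) then applies to $M_n$ for every $p$, including $p=2$.

Each $J_i$ has connected preimage, of finite order in $H_1(\tilde Y;\mathbb Z)$. Each suture lifts to a single curve of slope $\tilde\lambda_i+pn\tilde\mu_i$. So the cover of $M_n$ is the sutured manifold $\tilde M_{pn}$ associated with $\tilde J$. The transfer sends $\mu_i$ to $p\tilde\mu_i$. Hence $\pi^*$ maps $r^{-1}(\mathfrak s)$ injectively into $\tilde r^{-1}(\pi^*\mathfrak s)$.

We may assume $h(Y,\mathfrak s)\ne0$. Apply Lemma 6.1 to both $J$ and $\tilde J$. For large even $n$, some $\xi\in r^{-1}(\mathfrak s)$ takes the nonzero value in the lemma and has $\pi^*\xi$ outside the exceptional set upstairs. Then
$$2^{\ell-1}h(Y,\mathfrak s)=\dim SFH(M_n,\xi)\le\dim SFH(\tilde M_{pn},\pi^*\xi)\le2^{\ell-1}h(\tilde Y,\pi^*\mathfrak s).\qquad∎$$

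## 7. Proof of Theorem B

Fix $q\ge2$. Choose $a,b\ge2$ such that $a,b,q$ are pairwise coprime and
$$F:=ab-a-b>aq(q-1).$$
For $q=2$ one can take $(a,b)=(3,5)$.

The manifold $\tilde Y=S^3_0(T_{a,b})$ is the mapping torus of a map $f$ of order $ab$ on a closed surface of genus $g$, where $2g-1=F$. Let $c>1$ satisfy $cq\equiv1\pmod{ab}$, and let $Y$ be the mapping torus of $f^c$. Then $Y$ does not depend on the choice of $c$, and $\tilde Y$ is a cyclic $q$-fold cover of $Y$.

The Brieskorn sphere $\Sigma(a,b,c)$ is the $c$-fold cyclic branched cover of $T_{a,b}$. The $ab$-th power of the monodromy of $T_{a,b}$ is a boundary twist. Therefore $Y$ is $0$-surgery on the lifted knot in $\Sigma(a,b,c)$, and $\Sigma(a,b,c+ab)$ is $\pm1$-surgery on the same knot.

Both $Y$ and $\tilde Y$ have first homology $\mathbb Z$. Over a field $\mathbb K$, the two orientation systems give the specializations $T=\pm1$ of the twisted complex over $\Lambda=\mathbb K[T^{\pm1}]$. We use the twisted surgery exact triangles [OS2, §9], so the argument covers both systems.

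**The upper bound.** Large surgeries on the positive torus knot $T_{a,b}$ are L-spaces. So the integer surgery triangle places the twisted $\widehat{HF}$ of $\tilde Y$, in any spin$^c$ structure, in an exact triangle with two copies of $\Lambda$. It is therefore either $\Lambda^2$ or a cyclic torsion module. By the universal coefficient theorem, $\dim\widehat{HF}(\tilde Y,\mathfrak t;\mathbb K)\le2$ for all $\mathfrak t$.

**The lower bound.** It suffices to work over $\mathbb Q$. Put $R(c)=\operatorname{rk}\widehat{HF}(\Sigma(a,b,c))$. By the surgery triangle, the twisted homology of $Y$ has $\Lambda$-rank at least $R(c+ab)-R(c)$. Specializing $T$ cannot lower the rank. As $c\to\infty$ in its residue class, we get
$$\operatorname{rk}\widehat{HF}(Y)\ge\limsup_{c\to\infty}\frac{ab\,R(c)}c.\tag{6}$$

We use the following computation of Némethi [Ne] and Can–Karakurt [CK, Theorem 1.3]. Let $\Gamma$ be the semigroup generated by $ab$, $ac$ and $bc$, and let $N_0=cF-ab$. For $0\le n\le N_0$, put
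$$\Delta(n)=\begin{cases}+1&\text{if }n\in\Gamma,\\-1&\text{if }N_0-n\in\Gamma,\\0&\text{otherwise.}\end{cases}$$
The partial sums of $\Delta$ define the graded root that computes $HF^+(-\Sigma(a,b,c))$.

Let $P$ be the number of times that $+1$ is immediately followed by $-1$ among the nonzero values of $\Delta$. The root has $P+1$ leaves, so the kernel and cokernel of $U$ have ranks $P+1$ and $P$. Hence $R(c)=2P+1$.

For each residue $\rho$ mod $q$, let $s_\rho$ be the element of $\{0,a,\dots,(q-1)a\}$ congruent to $\rho$. Put $t_\rho=F-s_{F-\rho}$, which is also congruent to $\rho$. Then
$$\sum_\rho(t_\rho-s_\rho)=qF-aq(q-1).$$

Fix $\rho$ with $s_\rho<t_\rho$. For each integer $j$ with $jab\equiv-\rho\pmod q$, consider the integers
$$n_j=\frac{jab+s_\rho}{q}\ <\ n_j'=\frac{jab+t_\rho}{q}.$$
Modulo $ab$ we have $n_j\equiv cs_\rho$ and $n'_j\equiv ct_\rho$. Suppose that $cs_\rho\le n_j$ and $n'_j\le ct_\rho-ab$. Then
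$$n_j=cs_\rho+(n_j-cs_\rho)\in\Gamma,\qquad N_0-n'_j=c\,s_{F-\rho}+(ct_\rho-ab-n'_j)\in\Gamma.$$
So $\Delta(n_j)=+1$ and $\Delta(n'_j)=-1$. The number of such $j$ is $c(t_\rho-s_\rho)/ab-O(1)$, where the error is bounded independently of $c$.

The interval $[n_j,n'_j]$ lies in $[\,jab/q,\ (j+1)ab/q\,)$. So these intervals are disjoint as $j$ and $\rho$ vary, and each contributes at least one to $P$. Hence
$$P\ge\frac c{ab}\big(qF-aq(q-1)\big)-O(1).$$
By (6) and the choice of $a$ and $b$,
$$\operatorname{rk}\widehat{HF}(Y)\ge2qF-2aq(q-1)>(2q-2)F.$$

By the adjunction inequality [OS2, Theorem 7.1], $\widehat{HF}(Y)$ is supported in at most $2g-1=F$ spin$^c$ structures. So one of them has rank greater than $2q-2$. Since $b_1(Y)>0$, its Euler characteristic is zero [OS2, Proposition 5.1]. Its rank is therefore even, and hence at least $2q$. ∎
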